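\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\bK}{\mathbb K}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
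\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{Gaussian types and Zilber's Theorem for Banach structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of uncountably categorical Banach spaces, with or without additional predicates.
The argument has three parts.
\begin{itemize}
\item We study Gaussian types in stable theories, and classify those of an interpreted Hilbert space by the normal positive functionals on a von Neumann algebra.
\item We show that an uncountably categorical theory with a non zero type of this kind is coordinatised by a pure real, complex or quaternionic Hilbert space, and is strongly finitely based.
\item We show that this applies to all Banach structures.
Each model is the direct sum of its algebraic part and finitely many copies of a type-definable Hilbert space.
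This gives a strong form of Henson's Conjecture, as well as the theorems of Zilber and of Baldwin \& Lachlan for Banach structures.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Zilber's Theorem asserts that a totally categorical classical theory is one-based, and is therefore built from trivial or linear geometries (see \cite{Pil}).
Our aim is to prove its counterpart for Banach structures, that is, for expansions of infinite-dimensional Banach spaces in continuous logic.

Ben Yaacov, Berenstein \& Henson \cite{BBH} proposed a continuous substitute for one-basedness.
They call a stable theory \emph{strongly finitely based} (SFB) if convergence of canonical bases implies metric convergence of types, and they show that an $\aleph_0$-categorical stable theory is SFB exactly when its theory $T_P$ of beautiful pairs is $\aleph_0$-categorical.
They observed that $\aleph_0$-categoricity and $\aleph_0$-stability do not imply SFB, the $L^p$ lattices being a counter-example, and conjectured a version up to perturbation.
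Hanson \& Ibarlucía \cite{HI} refuted that version too.
None of these counter-examples is uncountably categorical, so the question remained open under Zilber's original hypothesis.

For Banach spaces this question meets an older one.
In the 1970s Henson conjectured that an uncountably categorical Banach space is very close to, and determined by, a Hilbert space.
Shelah \& Usvyatsov \cite{SU2} proved that every non separable model is prime over a separable model and a Morley sequence which spans a Hilbert space.
This does not describe the rest of the model, nor the structure induced on it.
They asked whether the Hilbert space can be taken type-definable and the base model prime, and conjectured an analogue of the Baldwin--Lachlan Theorem.
Hanson \cite{Han1} noted that the real span of a Morley sequence need not be type-definable, because of complex scalars.
The examples of Henson \& Raynaud \cite{HR} are direct sums of a fixed separable space and a Hilbert space.
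We prove that scalars are the only obstruction to type-definability, and that every example is such a direct sum.

\begin{thm*}
Let $T$ be an uncountably categorical theory of Banach structures, and let $X_0$ be the separable space of vectors algebraic over $\emptyset$.
There are $\bK \in \{\bR,\bC,\mathbb H\}$, an integer $k \geq 1$, a subspace $\bH$ which is a Hilbert space over $\bK$, and an isomorphic linear embedding $\Lambda$ of $\bH^k$, all type-definable over $\acl^{eq}(\emptyset)$, such that:
\begin{enumerate}
\item Every model $N$ is equal to $X_0 \oplus \Lambda\bigl(\bH(N)^k\bigr)$.
\item Every $\bK$-linear isometry $\bH(N) \to \bH(N')$ extends to an elementary embedding, and the models of $T$ are classified by $\dim \bH(N)$.
\item $T$ is SFB.
\end{enumerate}
In particular, $T$ has either one or $\aleph_0$ separable models.
If $T$ is totally categorical, then its models are linearly isomorphic to Hilbert spaces and $T_P$ is $\aleph_0$-categorical.
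\end{thm*}

Section~\ref{sec:Spaces} fixes the language of interpreted Banach spaces.
In Section~\ref{sec:Gauss} we study \emph{Gaussian} types, whose Morley sequences are invariant under rotations.
Using stability alone we obtain regression, a central limit theorem and, in a Hilbert space, a classification by covariance.

Section~\ref{sec:Pure} is the core of the paper, and concerns arbitrary metric structures.
Covariances are functionals on a von Neumann algebra.
For a well chosen Gaussian type, categoricity makes this algebra a factor and $\aleph_0$-stability makes it of type I.
A minimal projection then gives a pure Hilbert space, over which everything is algebraic, and SFB follows.

Banach structures are treated in two steps.
In Section~\ref{sec:Exist} we find a Gaussian type in an interpreted Hilbert space, and in Section~\ref{sec:Banach} we show that the original Banach space depends linearly on the pure Hilbert space.
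Zilber's Theorem for metric structures with no such Gaussian type remains open (Question~\ref{qst:General}).

\medskip

The theory $T$ is always complete and stable, in a countable language, with non compact models, and we use forking as in \cite{BU}.
Closures are taken with imaginaries, and definable predicates count as formulae.
We fix saturated models $\fC \prec \fD$, where $\fC$ is large and $\fD$ much larger, and work in $\fD$.
A \emph{global} type is a type over $\fC$, and \emph{small} means small with respect to $\fC$.
We also fix a non principal ultrafilter $\cU$ on $\mathbb N$.
Vector spaces and operator algebras are real unless stated otherwise; a complex Banach space is an expansion of a real one.

\section{Interpreted Banach spaces}
\label{sec:Spaces}

We start with the consequences of categoricity which we need.

\begin{fct}[\cite{Ben,SU1}, see also \cite{Han2}]
\label{fct:Cat}
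An uncountably categorical theory is $\aleph_0$-stable and its non separable models are saturated.
In an $\aleph_0$-stable theory there is an atomic model over every set, and every non empty set of types in countably many variables has non empty relatively open subsets of arbitrarily small diameter.
\end{fct}

\begin{lem}
\label{lem:Dom}
Let $N$ be a model, $A \supseteq N$, and let $N'$ be a model atomic over $A$.
\begin{enumerate}
\item If $z \ind_N A$ then $z \ind_N N'$.
\item Assume that $T$ is uncountably categorical and $A = NI$, where $I$ is a long enough Morley sequence in a non algebraic type over $N$.
Then $N'$ realises every type over $N$ in countably many variables, and every element of $N' \setminus N$ forks with $I$ over $N$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $D$ be the definable set of realisations of $\tp(e/A)$, where $e \in N'$ is a finite tuple.
For $\varphi$ over $A$, the formula $\sup_{x,x' \in D}|\varphi(x,z)-\varphi(x',z)|$ vanishes on $N$, hence at every $z \ind_N A$.
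Thus $\tp(e/A)$ has a unique extension to $Az$, which proves (i).
Item (ii) follows from (i) and saturation.
\end{proof}

\begin{dfn}
A Banach space $Y$ is \emph{interpreted} over a separable model $M$ if it is the closed span of the image of a map $\iota\colon P \to Y$, where $P$ is type-definable over $M$, and each $\|\sum_j \lambda_j \iota(b_j)\|$ is a continuous function of $\tp(\bar b/M)$.
\end{dfn}

The underlying space of a Banach structure is an example, as is $Y^k$ whenever $Y$ is.
So is the Hilbert space generated by a continuous positive semi-definite kernel on $P$; compare with the piecewise interpretable Hilbert spaces of Chevalier \& Hrushovski \cite{CH}.
When $Y$ is given, all models and parameter sets are assumed to contain $M$.

The group $\Aut(\fD/M)$ acts on $Y$ by linear isometries.
Vectors are hyperimaginaries, so by stability we may treat them as imaginaries.
Let $Y_k$ consist of the sums $\sum_{j \leq k}\lambda_j \iota(b_j)$ with $|\lambda_j| \leq 1$.
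A set of vectors is \emph{tight} if for every $\eps > 0$ it lies within $\eps$ of some $Y_k$.
For example, the conjugates of a vector form a tight set.
A tight set is contained in a \emph{piece}, by which we mean the set of limits of all sequences with $y_n \in Y_{k_n}$ and $\|y_n - y_{n+1}\| \leq 2^{-n}$, for a fixed sequence $(k_n)$.
A piece is a quotient of a type-definable set, so its types form a compact space.
The norm, the linear operations and the inclusions between pieces are continuous, and formulae on a piece are uniformly continuous for the norm.
Closures of sets of types are always taken inside a piece.
For types of vectors, $d(p,q)$ is the infimum of the norm distances between realisations.
This is a complete metric.

We write $Y(A) = Y \cap \acl(A)$.
If the averages of a Morley sequence in $\tp(y/\acl A)$ converge, their limit belongs to $Y(A)$.
We call it the \emph{mean} $E_A y$, and say that $y$ is \emph{centred} over $A$ if $E_A y = 0$.
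The mean is linear and contractive where it is defined, and $E_{AB}y = E_A y$ if $y \ind_A B$.
It exists whenever the Morley sequence is relatively weakly compact.
Indeed, a weak accumulation point is a limit of convex combinations of each tail, hence lies in $Y(A)$, and one may average these combinations over permutations.
If $Y$ is a Hilbert space then $E_A$ is the orthogonal projection onto $Y(A)$, and by compactness $Y(\bigcup A_i)$ is the closure of $\bigcup Y(A_i)$ for every directed family.

\begin{rmk}
\label{rmk:Move}
Let $y \ind_N B$.
If $y$ lies in the closed span of an $N$-invariant set, then it lies in the closed span of those members of the set which are independent from $B$ over $N$: move the approximating tuples over $Ny$.
Also, if $S$ is an $N$-invariant operator then $Sy \in \dcl(Ny)$, so $Sy \ind_N B$.
\end{rmk}

\begin{lem}
\label{lem:Acl}
Let $h_n$ be countable tuples of the same type over $N$, let $h = (h_n)_\cU$, and let $e = (e_n)_\cU \in \acl(Nh)$.
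For every $\eps > 0$ there are $e_n'$ such that $h_n e_n' \equiv_N he$ and $\lim_\cU d(e_n,e_n') \leq \eps$.
\end{lem}
\begin{proof}
Let $\bar c$ be a finite $\eps$-net in the compact set of conjugates of $e$ over $Nh$, and choose $h_n \bar c_n \equiv_N h\bar c$.
Then $(\bar c_n)_\cU \equiv_{Nh} \bar c$, so it is another such net.
\end{proof}

The next lemma extends Fact~\ref{fct:Cat} to families which are spread over infinitely many pieces.

\begin{lem}
\label{lem:Isolated}
Assume that $T$ is $\aleph_0$-stable.
Let $\cF$ be a non empty set of global types of vectors of $Y$, and let $c > 0$.
Then there is $q \in \cF$ which is not in the closure of any tight subset of $\{q' \in \cF : d(q,q') \geq c\}$.
\end{lem}
\begin{proof}
Let $b$ be a countable tuple of real variables.
Call a global type $r(b,y)$ \emph{good} if $r|_y \in \cF$ and any two of its realisations satisfy
\begin{equation}
\label{eq:Good}
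d(b,b') \leq \eta \quad \Longrightarrow \quad \|y-y'\| < c.
\end{equation}
Every vector is definable over $M$ and a countable real tuple, so by compactness we can fix $\eta > 0$ for which good types exist.
Choose an open set $V$ which meets $\{r|_b : r \text{ good}\}$ in a non empty set of diameter less than $\eta$.
Let $r$ be good with $r|_b \in V$, and let $q = r|_y$.

Let $y$ range over any piece containing $q$.
By compactness, $r$ has an open neighbourhood $U$, lying over $V$, such that \eqref{eq:Good} holds for any two tuples with types in $U$.
Restriction of variables is an open map, so the image of $U$ is a neighbourhood of $q$.
If $q' \in \cF$ is the restriction of $r' \in U$, then $r'$ is good.
Hence $d(r|_b,r'|_b) < \eta$, and $d(q,q') < c$.
\end{proof}

\section{Gaussian types}
\label{sec:Gauss}

Let $Y$ be an interpreted Banach space and $N$ a model.
Given $z \in Y$, we let $(z^i)$ denote a Morley sequence in $\tp(z/N)$, and write $z(v) = \sum v_i z^i$ for finitely supported $v \in \ell_2$.

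\begin{dfn}
A vector $a$, or its type, is \emph{Gaussian} over $N$ if
\[
\bigl(a(v_1),\ldots,a(v_n)\bigr) \equiv_N (a^1,\ldots,a^n)
\]
whenever $v_1,\ldots,v_n$ are orthonormal.
A $k$-tuple is Gaussian if it is so as a vector of $Y^k$.
An infinite tuple, or a subspace, is Gaussian if all its finite tuples are.
\end{dfn}

The name comes from the Kac--Bernstein characterisation of normal laws.
The minimal wide types of \cite{SU2} are Gaussian \cite{Han1}; what matters for us is the joint behaviour of several Gaussian vectors.

If $a$ is Gaussian then $\|a(v)\| = |v|\,\|a\|$, so $a(v)$ is defined for all $v$ in the Hilbert space $H$ whose basis indexes the Morley sequence.
The group $O(H)$ acts on $a(H)$ by elementary maps, and orthogonal subspaces have independent images.
A Gaussian vector is centred and conjugate to its opposite.
Gaussian tuples are preserved under linear combinations, norm limits, independent unions and non forking changes of the base model.

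For Gaussian types $\sigma$ and $\tau$, let $\sigma + \tau$ be the type of the sum of independent realisations (the convolution of Krivine \& Maurey \cite{KM}).
If $a \vDash \sigma$ and $t \geq 0$, let $t\sigma$ be the type of $\sqrt t\, a$, and let $\|\sigma\| = \|a\|$.
Then $\sigma + \sigma = 2\sigma$ and $\|\sigma\| \leq \|\sigma + \tau\|$.
If $d(\sigma+\tau,\sigma'+\tau) = \delta$, then replacing one summand at a time gives $d(n\sigma+\tau,n\sigma'+\tau) \leq n\delta$, whence
\begin{equation}
\label{eq:Cancel}
d(\sigma,\sigma') \leq \sqrt n\, \delta + 2\|\tau\|/\sqrt n.
\end{equation}
In particular addition is cancellative, and the Gaussian types form a cone in a real vector space.

On a Gaussian subspace, $Q(x) = \tp(x/N)$ satisfies $Q(x+y)+Q(x-y) = 2Q(x)+2Q(y)$, because $(x+y)(e_1)+(x-y)(e_2) = x(e_1+e_2)+y(e_1-e_2)$.
By the Jordan--von Neumann argument, $C(x,y) = \frac14\bigl(Q(x+y)-Q(x-y)\bigr)$ is biadditive and $C(x,x) = Q(x)$.
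We apply this in $Y^k$, writing $C_{jl}(x,y)$ when $x$ is placed in coordinate $j$ and $y$ in coordinate $l$.
For a Gaussian tuple we obtain
\begin{equation}
\label{eq:Pairs}
\tp(a_1,\ldots,a_k/N) = \sum_{j,l} C_{jl}(a_j,a_l).
\end{equation}
Thus its type is determined by the types of its pairs, and a Gaussian pair $(x,y)$ is independent if and only if $C_{12}(x,y) = 0$.

\begin{lem}[Regression]
\label{lem:Regression}
Let $(a,b)$ be Gaussian over $N$, where $a$ and $b$ may be tuples.
Then $\xi = E_{Na}b$ exists and belongs to $\dcl(Na)$, the tuple $(a,b,\xi)$ is Gaussian, and $b - \xi \ind_N a$.
\end{lem}
\begin{proof}
Let $b = b_1,b_2,\ldots$ be a Morley sequence over $\acl(Na)$, and take $n$ independent copies $(a^i,b^i_1,b^i_2,\ldots)$ of the whole tuple.
The columns $(b^i_j)_{i \leq n}$ form a Morley sequence over $\acl(Na^1 \ldots a^n)$, and still do after a rotation in the index $i$.
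The type of such a configuration is determined by that of $(a^i,b^i_1)_{i \leq n}$.
Therefore $(a,b_1,b_2,\ldots)$ is Gaussian.

By symmetry and biadditivity, differences $b_j - b_{j'}$ over disjoint pairs of indices are pairwise independent, hence independent.
So the averages of the $b_j$ over two disjoint sets of size $m$ are at distance $\|b_1-b_2\|/\sqrt m$.
Comparing the averages $\bar b_m$ and $\bar b_{m'}$ of initial segments with an average over a disjoint set of size $mm'$, we see that $(\bar b_m)$ is Cauchy.
Moreover $C_{12}(a,b-\bar b_m) = 0$, and in the limit $b - \xi \ind_N a$.

It remains to see that $\xi \in \dcl(Na)$.
Take two independent copies of $(a,\xi)$.
Then $\xi^1+\xi^2$ is algebraic over $N(a^1+a^2)$, while $\xi^2-\xi^1$ is centred over this set.
So $\xi^1+\xi^2 = 2E_{N(a^1+a^2)}\xi^2$, and $\xi^1 \in \dcl(Na^1a^2\xi^2)$.
Since the copies are independent over a model, $\xi^1 \in \dcl(Na^1)$.
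\end{proof}

We call $\xi$ a \emph{linear function} of $a$ over $N$ if $\xi \in \dcl(Na)$ and $(a,\xi)$ is Gaussian.
Such a $\xi$ may be adjoined to any Gaussian tuple containing $a$, and the result is Gaussian.

Gaussian types are produced by the Dvoretzky--Milman phenomenon, as in \cite{SU2,Han1}.
We need a canonical form of the construction.

\begin{lem}
\label{lem:Milman}
Let $u_n\colon \bR^n \to Y$ be linear maps which send the unit spheres into one tight set.
Integration over orthonormal $k$-frames of $\bR^n$,
\[
\varphi\bigl(z^1,\ldots,z^k,(c_n)_\cU\bigr) = \lim_\cU \int \varphi(u_nv_1,\ldots,u_nv_k,c_n)\,d\bar v,
\]
defines the type over $N^\cU$ of a sequence $(z^i)$.
This is a Morley sequence in a Gaussian type over some model $N_1 \succeq N^\cU$.
Moreover, $\tp(z^1/N^\cU)$ is in the closure of the set of types of vectors $(u_nv_n)_\cU$ with $|v_n| = 1$.
\end{lem}
\begin{proof}
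By concentration of measure on Stiefel manifolds \cite{MS}, for large $n$ any finitely many of the integrands are close to their integrals at most frames.
This gives consistency and the last assertion.
The sequence is invariant under every $O(k)$, so it is indiscernible.
Index it by $\mathbb Z$.
Its positive part is a Morley sequence in a stationary type over the union of $N^\cU$ and the negative part, and we let $N_1$ be a model containing this union, independently.
\end{proof}

The base $N_1$ can be removed by averaging.

\begin{lem}
\label{lem:LLN}
Assume that $Y$ is reflexive.
Let $\bar a$ be a finite Gaussian tuple over $N_1 \succeq N$ such that $a_j \ind_N N_1$ for each $j$.
Let $N_1,N_2,\ldots$ be a Morley sequence over $N$ in a large saturated model $N'$, and let $\sigma_i$ be the non forking extensions to $N'$ of the corresponding conjugates of $\tp(\bar a/N_1)$.
Then $\frac1m\sum_{i \leq m}\sigma_i$ converges in $d$ to a Gaussian type which does not fork over $N$.
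\end{lem}
\begin{proof}
We consider each term of \eqref{eq:Pairs}.
The diagonal terms do not depend on $i$.
For $j \neq l$, let $a \equiv_N a_j$ be independent from $N'$, and let $\xi_i$ be the linear function of $a$ over $N_i$ which corresponds to $E_{N_1a_j}a_l$.
By Lemma~\ref{lem:Regression} the $(j,l)$ term of $\sigma_i$ is $C_{jl}(a,\xi_i)$, so that of the average is $C_{jl}(a,\frac1m\sum\xi_i)$.
Now $(\xi_i)$ is a Morley sequence over $Na$, so its averages converge to a vector of $Y(Na)$.
It follows that $\frac1m\sum\sigma_i + \tau_m = \upsilon_m$, where $\tau_m$ and $\upsilon_m$ are Gaussian types converging to types which do not fork over $N$.
By \eqref{eq:Cancel} the averages converge, and by cancellation their limit is invariant under $\Aut(N'/N)$.
\end{proof}

\begin{prp}
\label{prp:Hat}
Assume that $Y$ is reflexive.
Let $Z$ be the linear span of the vectors which are Gaussian over $N$, or its closure if $Y$ is a Hilbert space.
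In some elementary extension there is a linear map $z \mapsto \hat z$ from $Z$ onto a Gaussian subspace over $N^\cU$ with the following properties.
\begin{enumerate}
\item The type $\gamma(z) = \tp(\hat z/N^\cU)$ depends only on $\tp(z/N)$.
If $z$ is Gaussian, it is the non forking extension of $\tp(z/N)$.
\item For a finite tuple $z$ in $Z$, the set $\{z(v) : |v|=1\}$ is tight, and $\tp(\hat z/N)$ is in the closure of the set of its types.
\end{enumerate}
\end{prp}
\begin{proof}
Let $z$ be a finite tuple of vectors, each of which is Gaussian.
Lemma~\ref{lem:Milman} applies to $v \mapsto z(v)$ and gives a Gaussian type over some $N_1 \succeq N^\cU$.
In each single coordinate the sequence obtained is a Morley sequence over $N^\cU$, in the non forking extension of the original type.
So each coordinate is independent from $N_1$ over $N^\cU$, and Lemma~\ref{lem:LLN} gives a Gaussian type $\gamma(z)$ over $N^\cU$.

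Both steps depend only on $\tp(z/N)$, and commute with linear combinations of coordinates.
They therefore define a coherent family of types for all tuples in the linear span, which we realise.
In a Hilbert space $\|z(v)-z'(v)\| = \|z-z'\|$ for $|v|=1$, so tightness and convergence pass to the closure.

For (ii), let $\Sigma$ be the closure of the set of types over $N^\cU$ of tuples $(z(v_n))_\cU$ with $|v_n|=1$.
This set of types is closed under taking $\alpha x + \beta y$ with $x,y$ independent and $\alpha^2+\beta^2=1$.
So is $\Sigma$, because the non forking product of types is separately continuous.
By Lemma~\ref{lem:Milman}, $\Sigma$ contains the restriction of each $\frac1m\sum\sigma_i$, hence it contains $\gamma(z)$.
\end{proof}

Operator algebras enter through the following factorisation theorem.
For a discrete group $G$, let $\|\cdot\|_*$ denote the norm of the full group $C^*$-algebra.

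\begin{fct}[Blecher \& Paulsen \cite{BP}]
\label{fct:BP}
If $S \in \bC G$ and $\|S\|_* < 1$, then $S = \alpha_0D_1\alpha_1 \cdots D_m\alpha_m$, where the $\alpha_i$ are rectangular scalar matrices of norm at most one and the $D_i$ are diagonal matrices with diagonal entries in $G$.
\end{fct}

If $S \in \bR G$ then the $\alpha_i$ may be taken real, by replacing complex numbers with $2 \times 2$ matrices.
The next lemma is close in spirit to the representation theorem of Kalton, Lorist \& Weis \cite{KLW}.

\begin{lem}
\label{lem:Contraction}
Let $z \mapsto \hat z$ be a linear map from a vector space $Z$ to a Gaussian subspace, and let $\gamma(z)$ be the type of $\hat z$.
Let $G$ act linearly on $Z$, preserving $\gamma$.
If $S \in \bR G$ and $\|S\|_* < 1$, then $\gamma(z) = \gamma(Sz)+\tau$ for some Gaussian type $\tau$.
In particular $\|\gamma(Sz)\| \leq \|\gamma(z)\|$.
\end{lem}
\begin{proof}
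For a column $(z_j) \in Z^k$ consider $\sum_j \gamma(z_j)$, which is the type of $\sum_j \hat z_j(e_j)$.
It is unchanged when the column is multiplied by an orthogonal matrix, or by some $D_i$.
A contraction is a corner of an orthogonal matrix, so multiplying by some $\alpha_i$ only removes a summand.
\end{proof}

For the rest of this section $Y$ is a Hilbert space.
Let $Z^N$ be the closed span of the vectors which are Gaussian over $N$, and let $\cM^N$ be the von Neumann algebra of operators on $Z^N$ which commute with $\Aut(\fD/N)$.
The \emph{covariance} of $z \in Z^N$ is the functional $S \mapsto \langle Sz,z\rangle$ on $\cM^N$.
For $Y^k$ the corresponding algebra is $M_k(\cM^N)$, so tuples are covered as well.

\begin{thm}
\label{thm:Cov}
\mbox{}
\begin{enumerate}
\item Every normal positive functional on $\cM^N$ is the covariance of a Gaussian vector.
\item Gaussian vectors with the same covariance have the same type over $N$.
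\item The linear functions of a Gaussian vector $a$ are the members of $\overline{\cM^N a}$.
\item Let $z \in Z^N$, let $x$ be Gaussian with the same covariance, and let $N' \succeq N$.
Then the non forking extension of $\tp(x/N)$ to $N'$ is in the closure of the set of non forking extensions of the types $\tp(z(v)/N)$, $|v|=1$.
\end{enumerate}
\end{thm}
\begin{proof}
If $a$ is Gaussian then every member of $\overline{\cM^N a}$ is a linear function of $a$.
Let $(a_i)$ be an independent family which realises each Gaussian type infinitely often.
Then $\bigoplus_i \overline{\cM^N a_i}$ is a Gaussian subspace on which $\cM^N$ acts faithfully and normally, with infinite multiplicity.
In such a representation every normal positive functional is given by a vector.
This proves (i).

Let $z,z' \in Z^N$ have the same covariance, and let $G = \Aut(\fD/N)$.
Then $z' = uz$ for a partial isometry $u$ commuting with $\cM^N$, that is, in the bicommutant of $G$.
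By Kaplansky's Density Theorem there are $S_n \in \bR G$ with $\|S_n\|_* < 1$ and $S_nz \to z'$.
The map of Proposition~\ref{prp:Hat} is isometric, by item (ii) there.
So Lemma~\ref{lem:Contraction} gives $\gamma(z) = \gamma(S_nz)+\tau_n$ with $\|\tau_n\|^2 = \|z\|^2-\|S_nz\|^2 \to 0$, and $\gamma(z) = \gamma(z')$.
This proves (ii), as well as (iv) for $N' = N$.

For (iii), let $\xi$ be a linear function of $a$ orthogonal to $\cM^N a$.
Then $(a,\xi)$ has the covariance of an independent pair.
By (ii), $\xi \ind_N a$, so $\xi = 0$.

For (iv) in general, we may assume that $N'$ is large and saturated and that $z \ind_N N'$.
By Remark~\ref{rmk:Move}, $z$ lies in the closed span $Z_0 \subseteq Z^{N'}$ of the Gaussian vectors over $N$ which are independent from $N'$.
Let $x'$ be Gaussian over $N'$, with the covariance of $z$ on $\cM^{N'}$.
By (ii) its type is invariant over $N$, so $x' \ind_N N'$ and $x' \in Z_0$.
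Each $S \in \cM^N$ preserves $Z_0$, and its restriction, extended by zero, belongs to $\cM^{N'}$.
Hence $x'$ and $z$ have the same covariance on $\cM^N$, and $x' \equiv_N x$.
Now apply the case already proved, over $N'$.
\end{proof}

We conclude by showing how to differentiate a function of Gaussian vectors.

\begin{fct}[Kirillov, Olshanski; see \cite{Nee}]
\label{fct:KO}
Let $H$ be separable and infinite-dimensional.
Every strongly continuous unitary representation of $O(H)$, with the strong topology, is a direct sum of subrepresentations of the $H_\bC^{\otimes k}$, $k \geq 0$.
\end{fct}

\begin{lem}
\label{lem:Derivative}
Let $a$ be Gaussian over $N$ and let $H$ be infinite-dimensional.
For $F \subseteq H$ write $A_F = \acl(Na(F))$ and $E_F = E_{A_F}$.
Let $K \subseteq Y(A_H)$ be a closed subspace, not contained in $Y(N)$, which is invariant under every $E_F$ and under every automorphism over $N$ preserving $a(H)$.
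Then there are a unit vector $v \in H$ and a model $N' \succeq N$, with $a(v) \ind_N N'$, such that $K$ contains a non zero linear function of $a(v)$ over $N'$.
\end{lem}
\begin{proof}
There are a finite-dimensional $F$ and $y \in K \cap A_F$ with $y \notin Y(N)$.
Let $H_1 \perp F$ be separable and infinite-dimensional.
The group $O(H_1)$ acts on $\dcl(A_F\,a(H_1))$ fixing $A_F$, and acts strongly continuously on the intersection $K_1$ of this set with $K$.
We note that
\begin{quote}
$(*)$ a vector of $K_1$ which is fixed by $O(H')$, where $H' \subseteq H_1$ is infinite-dimensional, belongs to $A_{F \oplus (H_1 \ominus H')}$.
\end{quote}
Indeed, up to $\eps$ it depends on a finite-dimensional part of $H'$, which can be moved to an orthogonal, hence independent, position.

We claim that the action on $K_1$ is not trivial.
For an isometry $j\colon F \to H_1$, let $F_\theta$ be the image of $\cos\theta + j\sin\theta$.
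By Lemma~\ref{lem:Acl}, $E_{F_\theta}y \to y$ as $\theta \to 0$.
So $y' = E_{F_\theta}y \notin Y(N)$ for some $\theta = \pi/2m$, and $y' \in K_1$.
Suppose that the action is trivial.
Then $y' \in A_F \cap A_{F_\theta}$ by $(*)$.
Call two subspaces \emph{adjacent} if they are the image of $(F,F_\theta)$ under a member of $O(H)$; this relation is symmetric.
The subspaces adjacent to a given $F'$ are conjugate under automorphisms fixing $A_{F'}$ pointwise.
So if $y' \in A_{F'} \cap A_{F''}$ for one $F''$ adjacent to $F'$, the same holds for all of them.
Following the chain $F,F_\theta,F_{2\theta},\ldots$ we obtain $y' \in A_F \cap A_{jF} = \acl(N)$, a contradiction.

By Fact~\ref{fct:KO} there is a non zero bounded equivariant map $B\colon H_1^{\otimes k} \to K_1$ with $k \geq 1$.
Products of orthonormal vectors are total in $H_1^{\otimes k}$.
So there are orthonormal $e_1,\ldots,e_{k-1}$ such that $x(v) = B(e_1 \otimes \cdots \otimes e_{k-1} \otimes v)$ does not vanish on their orthogonal complement $H_2 \subseteq H_1$.
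Let $N'$ contain $A_F$ and the $a(e_i)$, and be independent from $a(H_2)$.
The map $v \mapsto x(v)$ is linear and $O(H_2)$-equivariant, and $x(v) \in \acl(N'a(v))$ by $(*)$.
Thus $(a(v),x(v))$ is Gaussian over $N'$, and Lemma~\ref{lem:Regression} concludes.
\end{proof}

\section{Pure Hilbert spaces and SFB}
\label{sec:Pure}

In this section $T$ is uncountably categorical, but need not be a theory of Banach structures.

\begin{dfn}
A Hilbert space $Y \neq 0$ interpreted over $M$ is \emph{pure} if $Y(M) = 0$, it has an $M$-invariant structure of Hilbert space over some $\bK \in \{\bR,\bC,\mathbb H\}$, and for every model $N \succeq M$ the type over $N$ of a tuple in $Y \ominus Y(N)$ is determined by its $\bK$-valued Gram matrix.
\end{dfn}

To find such a space we first turn non orthogonality of types into a linear statement.

\begin{lem}
\label{lem:Trace}
Let $Y$ be an interpreted Hilbert space and $p$ a non zero global Gaussian type in $Y$.
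Let $W \subseteq Y$ be a closed subspace, invariant over a small $N_0 \prec \fC$ and not contained in $Y(N_0)$.
Then $W \cap \overline{\cM^\fC a} \neq 0$ for some $a \vDash p$.
\end{lem}
\begin{proof}
The space $W$ is not small, so we may assume that $p$ does not fork over $N_0$.
It is invariant under $E_A$ for all $A \supseteq N_0$, so it contains a non zero centred vector.
Replace the type of this vector with a centred forking extension for as long as possible.
A union of centred types is centred, so by local character the process stops.
We obtain a small model $N \succeq N_0$ and a non zero centred type $r$ over $N$, realised in $W$, such that $y \vDash r$ and $E_{NB}y = 0$ imply $y \ind_N B$.

Let $a(H)$ be spanned by a long Morley sequence over $N$ in the non forking extension of $p|_{N_0}$.
By Lemma~\ref{lem:Dom} some $y \vDash r$ forks with $a(H)$, so $E_{Na(H)}y \neq 0$.
Lemma~\ref{lem:Derivative} therefore applies to $K = W \cap Y(Na(H))$, and gives a non zero linear function in $W$ of some $a(v)$ over some $N'$.
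After an automorphism over $N_0$ we have $N' \prec \fC$ and $a(v) \ind_{N'} \fC$.
Now use Theorem~\ref{thm:Cov}(iii).
\end{proof}

For a Gaussian type $\psi$ over $M$, let $Y_\psi$ be the closed span of its realisations, and let $\psi|N$ be its non forking extension to $N$.
Say that $\psi$ is \emph{full} if
\[
Y_\psi \ominus Y_\psi(N) = Y_{\psi|N} \qquad \text{for every model } N \succeq M.
\]
If $\psi$ is full, so is every Gaussian type $\psi'$ over a larger model which is realised in $Y_\psi$.
To see this, apply the orthogonal projection onto $Y_{\psi'}$ and use Remark~\ref{rmk:Move}.

\begin{lem}
\label{lem:Full}
If an interpreted Hilbert space has a non zero Gaussian type, then it has a non zero full one over a separable model.
\end{lem}
\begin{proof}
For separable $N \prec \fC$, let $Z^N_0$ be the closed span of the Gaussian vectors over $N$ which are independent from $\fC$.
Call $x \in Z^N$ \emph{singular over $N$} if it is Gaussian over $\fC$ and orthogonal to $Z^N_0$.
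Singular vectors are preserved by $\cM^N$, by limits, and by sums which are independent over $\fC$.

We claim that for some $N$, a non zero projection $e \in \cM^N$ annihilates all singular vectors.
Suppose not.
Let $q$ be a global Gaussian type of norm one, and choose $N$ over which it does not fork.
The proof of Theorem~\ref{thm:Cov}(i), applied to a family of singular vectors independent over $\fC$, gives a singular $x$ with the covariance of $q|_N$.
Consider a neighbourhood of $q$, defined over a countable tuple $c$.
By Theorem~\ref{thm:Cov}(iv) it contains the non forking extension of some $\tp(x(v)/N)$.
Let $N_1 \succeq N$ be separable with $x \ind_{N_1} \fC$.
Choose conjugates of $N_1$ in $\fC$, independent over $N$ from each other and from $c$.
Let the $x^i$ realise the corresponding conjugates of $\tp(x/\fC)$, independently over $\fC$.
Then $(x^i)$ is a Morley sequence over $Nc$, so $\tp(x(v)/\fC)$ lies in our neighbourhood.
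But $x(v)$ is singular of norm one, whereas $q$ is realised in $Z^N_0$, so the two types are at distance $\sqrt 2$.
As the $x(v)$ form a tight set and $q$ was arbitrary, this contradicts Lemma~\ref{lem:Isolated}.

Rename this model $M$, and let $\psi$ be a non zero Gaussian type over $M$ realised in $eZ^M$.
Suppose that $W = Y_\psi \ominus \bigl(Y_\psi(N) \oplus Y_{\psi|N}\bigr)$ contains some $w \neq 0$.
Replacing $N$ with a submodel over which $\tp(w/N)$ does not fork, we may assume that it is separable and contained in $\fC$.
By Lemma~\ref{lem:Trace}, $W$ contains a non zero global Gaussian vector $x$.
By Remark~\ref{rmk:Move}, the projection of $Z^M_0$ onto $Y_\psi$ is contained in $Y_{\psi|N}$.
So $x$ is singular over $M$, and $x = ex = 0$, a contradiction.
\end{proof}

We shall need one result from the structure theory of von Neumann algebras.

\begin{fct}[Haagerup \& St\o rmer {\cite[Theorem~11.1]{HS}}]
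\label{fct:HS}
A $\sigma$-finite complex von Neumann algebra with no direct summand of type $\mathrm I$ has a faithful normal state whose centraliser is of type $\mathrm{II}_1$.
\end{fct}

The second step of the next proof adapts the known reason why non commutative $L^p$ spaces \cite{Mar} and $\mathrm{II}_1$ factors \cite{FHS} are unstable: commutation of matrices has the order property.

\begin{thm}
\label{thm:Pure}
If some interpreted Hilbert space has a non zero Gaussian type, then there is a pure Hilbert space over a separable model.
\end{thm}
\begin{proof}
Let $\psi$ be a non zero full type over $M$, and replace the ambient space with $Y = Y_\psi$.
Then $Z^N = Y \ominus Y(N) = Y_{\psi|N}$ for all $N$.
Let $Z = Z^\fC$, $\cM = \cM^\fC$ and $a \vDash \psi|\fC$.
The conjugates of $a$ span $Z$, so $a$ is a separating vector for $\cM$, which is therefore $\sigma$-finite.

First, we claim that $\cM$ has no central projection $z \neq 0,1$.
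Otherwise $za$ and $(1-z)a$ are non zero Gaussian vectors, whose types do not fork over some small $N$.
Let $W$ be the closed span of the realisations of $\tp((1-z)a/N)$.
It is orthogonal to every realisation of $\tp(za/N)$, since any pair of vectors can be moved over $N$ to be independent from $\fC$.
Hence $W \perp zZ$.
This contradicts Lemma~\ref{lem:Trace} for $p = \tp(za/\fC)$.

Second, we claim that $\cM$ has a minimal projection.
Suppose not.
The centre of $\cM$ is $\bR$ or $\bC$, so its complexification $\cM_\bC$ is a sum of at most two factors.
Neither is of type I, since a minimal projection $f \in \cM_\bC$ would give a projection $f \vee \bar f \in \cM$ with finite-dimensional corner.
Let $\varphi$ be a state on $\cM_\bC$ as in Fact~\ref{fct:HS}, with centraliser $\mathcal R$.
View $\cM_\bC$ as the commutant in $M_2(\cM)$ of the complex structure $J$ on $Z^2$.
By Theorem~\ref{thm:Cov}, the normal state $\omega(S) = \frac12\operatorname{Re}\varphi(S-JSJ)$ on $M_2(\cM)$ is the covariance of a global Gaussian vector $x \in Z^2$.
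This state is invariant under conjugation by unitaries of $\mathcal R$.

Let $\cF$ consist of the global types of the vectors $y = ex/\|ex\|$, where $e \in \mathcal R$ is a non zero projection.
Fix such $e$ and $y$.
By Theorem~\ref{thm:Cov}(ii), $uy \equiv_\fC y$ for every unitary $u$ of $e\mathcal Re$.
This algebra is of type $\mathrm{II}_1$, so it contains infinitely many commuting unital copies of $M_2(\bC)$.
Choose anticommuting self-adjoint unitaries $A_i,A_i'$ in the $i$th copy, and let
\[
B_j = A_1' \cdots A_j', \qquad y_{ij} = (A_iy + B_jy)/\sqrt 2.
\]
The $A_iy$ and $B_jy$ are conjugates of $y$, so the $y_{ij}$ form a tight set.
If $i \leq j$ then $A_i$ and $B_j$ anticommute, so $(A_i+B_j)/\sqrt2$ is unitary and $y_{ij} \equiv_\fC y$.
If $i > j$ they commute, and $f = (e+A_iB_j)/2$ is a projection with $\omega(f) = \omega(e)/2$.
In this case $y_{ij} = \sqrt2\,A_ify$ has the covariance of $\sqrt 2\,fy$, so its type is in $\cF$.
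The operator $e-f$ annihilates the realisations of this type, and sends those of $\tp(y/\fC)$ to vectors of norm $1/\sqrt2$.
So the two types are at distance at least $1/\sqrt2$.
On the other hand, no formula has the order property, so $\tp(y/\fC)$ is in the closure of $\{\tp(y_{ij}/\fC) : i > j\}$.
This contradicts Lemma~\ref{lem:Isolated}.

Let then $e \in \cM$ be a minimal projection.
By the Gelfand--Mazur Theorem, $\bK = e\cM e$ is $\bR$, $\bC$ or $\mathbb H$.
Replace $a$ with $ea$, enlarge $M$ so that $\bK a \ind_M \fC$, and replace $\psi$ with $\tp(a/M)$ and $Y$ with the new $Y_\psi$.
The type $\psi$ is still full, and now $\cM^\fC = \bK$.
For $M \preceq N \prec \fC$, restriction $\cM^N \to \bK$ is injective, since the conjugates of $a$ span $Z^N$, and surjective by Theorem~\ref{thm:Cov}(iii).
Thus $Y$ is a Hilbert space over $\bK$, and over every small model the covariance of a tuple is its Gram matrix.

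Third, we claim that for small $N \succeq M$ every finite tuple in $Y \ominus Y(N)$ is Gaussian over $N$.
By Theorem~\ref{thm:Cov}(ii) and local character, this will complete the proof.
Let $a(H)$ be spanned by a long Morley sequence in $\psi|N$, and let $N'$ be atomic over $Na(H)$.
By Lemma~\ref{lem:Dom}(ii) it is enough to show that
\[
Y(N') = Y(N) \oplus \overline{\operatorname{span}}\,\bK a(H).
\]
Let $y \in Y(N')$ and let $y'$ be a conjugate of $y$ over $Na(H)$.
Then $y'$ also lies in an atomic model.
By Lemma~\ref{lem:Dom}(i), every realisation of $\psi|N'$ is independent from $y'$ over $N$, hence orthogonal to it.
Since $\psi$ is full, $y' \in Y(N')$.
So $y$ has boundedly many conjugates, and $Y(N') = Y(Na(H))$.
Let $K$ be the orthogonal complement of the right hand side in this space.
If $K \neq 0$, then by Lemma~\ref{lem:Derivative} it contains a non zero linear function of some $a(v)$.
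But by Theorem~\ref{thm:Cov}(iii) such a function belongs to $\bK a(v)$.
\end{proof}

From now on $Y$ is pure over $M$.
Its subspaces are closed $\bK$-subspaces, orthogonality is understood over $\bK$, and we write $[F] = \acl(MF)$.
The unit sphere of $Y$ is the set of realisations of one type $\psi$ over $M$.
For a tuple $\bar y$ in $Y$ and $B \supseteq M$ we have
\begin{equation}
\label{eq:Indep}
\bar y \ind_M B \quad \Longleftrightarrow \quad \bar y \perp Y(B).
\end{equation}
Indeed, assume that $\bar y \perp Y(B)$, and extend $B$ to a model $N$ with $N \ind_B \bar y$.
Then $\bar y \perp Y(N)$, so $\bar y$ has the same type over $N$ as a copy which is independent from $N$.
The other implication is clear.

\begin{thm}
\label{thm:Lattice}
Every algebraically closed set containing $M$ is a model.
The maps $N \mapsto Y(N)$ and $F \mapsto [F]$ are inverse bijections between models containing $M$ and subspaces of $Y$.
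\end{thm}
\begin{proof}
A vector orthogonal to $F$ is independent from $F$, by purity, so $Y([F]) = F$.
Let $A \supseteq M$ be algebraically closed and $A_0 = [Y(A)]$, and suppose that $e \in A \setminus A_0$.
Choose a model $N \supseteq A_0$ with $N \ind_{A_0} e$.
By Lemma~\ref{lem:Dom}, $e$ forks over $N$ with a Morley sequence in $\psi|N$.
By \eqref{eq:Indep} there is a non zero $y \in Y(Ne) \ominus Y(N)$.

Let $(N_i,y_i)$ be a Morley sequence in the type of $(N,y)$ over $D = \acl(A_0e)$.
The $N_i$ are independent over $A_0$, from each other and from $D$.
Hence $y_i \ind_{N_i} (N_j)_j$, and $y_i$ is centred over $(N_j)_j$.
By \eqref{eq:Indep}, $(y_i)_i \ind_M (N_j)_j$.
Also $y_i \perp Y(A_0) = Y(D)$, so $y_i \ind_M D$, and the $y_i$ are independent over $A_0$.
Altogether, the pairs $(N_i,y_i)$ are independent over $A_0$.
Being indiscernible over $D$, they are independent from $D$ over $A_0$.
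Thus $y \ind_N e$, so $y = 0$, a contradiction.
We conclude that $A = [Y(A)]$.

Finally, let $N'$ be atomic over $A$.
A vector of $Y(N') \ominus Y(A)$ is independent from $A$ over $M$, hence from $N'$, so it is zero.
Therefore $N' = [Y(A)] = A$.
\end{proof}

In an algebraically closed field, an ultrapower of an extension of transcendence degree one has infinite degree.
The following result says that nothing of the kind happens here.

\begin{prp}
\label{prp:Ultra}
If $M \preceq N_n \preceq \fC$, then $Y\bigl(\prod_\cU N_n\bigr) = Y(M^\cU) \oplus \prod_\cU Y(N_n)$.
\end{prp}
\begin{proof}
By \L o\'s's Theorem, if $h_n \vDash \psi|N_n$ then $(h_n)_\cU \vDash \psi|\prod_\cU N_n$.
This shows that the sum is orthogonal.
It also reduces the statement to the case $N_n = \fC$, by splitting each vector of $Y(\fC)$ along $Y(N_n)$.

Let $F_0 = Y(M^\cU) \oplus Y(\fC)^\cU$, and suppose that $g \in Y(\fC^\cU)$ is a unit vector orthogonal to $F_0$.
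It is definable over $M$ and a countable tuple $(b_n)_\cU$.
Choose $s^i_n \in \Aut(\fC/M)$ such that $(s^i_nb_n)_i$ is independent over $M$ for each $n$.
The automorphisms $s^i = (s^i_n)_\cU$ preserve $F_0$, and the vectors $s^ig$ are independent over $M^\cU$.
They therefore span an infinite-dimensional subspace $F \perp F_0$.
By Theorem~\ref{thm:Lattice} and purity, $[F]$ realises every type over $M$.

Choose $c > 0$ such that the set $\cF$ of types over $M$ of real elements $e$ with $d(e,M) > c$ is not empty.
Let $q \in \cF$ be realised by $e = (e_n)_\cU \in [F]$.
Since $e \ind_M [F_0]$, we have $d(e,[F_0]) > c$.
Now $[F_0]$ contains $M^\cU$.
It also contains $(e_n')_\cU$ whenever all $e_n' \in \fC$ realise $q$, because $e_n' \in \acl(Mh_n)$ for tuples $h_n$ in $Y(\fC)$ such that $\tp(e_n'h_n/M)$ is constant.
So for $\cU$-almost all $n$, the type $\tp(e_n/M)$ belongs to $\cF$ and is at distance more than $c$ from $q$.
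These types converge to $q$ along $\cU$, contradicting Fact~\ref{fct:Cat}.
\end{proof}

\begin{thm}
\label{thm:SFB}
Let $T$ be uncountably categorical, and assume that some interpreted Hilbert space has a non zero Gaussian type.
Then $T$ is SFB.
\end{thm}
\begin{proof}
Let $q_n$ and $q$ be types over a model $N$ whose canonical bases satisfy $\operatorname{Cb}(q_n) \to \operatorname{Cb}(q)$.
It is enough to show that $\lim_\cU d(q_n,q) = 0$, since the same applies to every sub-sequence.
Non forking extension preserves canonical bases and distances, so we may assume that $M \preceq N \prec \fC$ with $N$ small.
Let $e_n \in \fC$ realise $q_n$.
Convergence of the canonical bases implies that $e = (e_n)_\cU$ realises the non forking extension of $q$ to $N^\cU$.

Let $h$ be an orthonormal basis of the separable space $Y(Ne) \ominus Y(N)$.
Then $e \in \acl(Nh)$ and $h \perp Y(N^\cU)$.
By Proposition~\ref{prp:Ultra}, $h$ lies in $\bigl(Y(\fC) \ominus Y(N)\bigr)^\cU$.
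By the Gram--Schmidt process $h = (h_n)_\cU$, where each $h_n$ is orthonormal and orthogonal to $Y(N)$.
These tuples have the same type over $N$, and Lemma~\ref{lem:Acl} concludes.
\end{proof}

\begin{qst}
\label{qst:General}
Let $T$ be uncountably categorical, with no imaginary type of $U$-rank one.
Must some interpreted Hilbert space have a non zero Gaussian type?
\end{qst}

\section{From Banach spaces to Hilbert spaces}
\label{sec:Exist}

From now on $T$ is an uncountably categorical theory of Banach structures: its home sort is the unit ball of an infinite-dimensional Banach space.
We write $X$ for this space in $\fD$.
Dvoretzky's Theorem provides Gaussian types in $X$, but Section~\ref{sec:Pure} requires one in a Hilbert space.
We use the following results.

\begin{fct}
\label{fct:Banach}
\mbox{}
\begin{enumerate}
\item A Banach space whose norm is stable in the sense of \cite{KM}, such as $X$, is weakly sequentially complete \cite{GL}.
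\item If an infinite-dimensional Banach space $X$ does not contain the $\ell_1^n$ uniformly, then there are uniformly bounded linear maps $u_n\colon \ell_2^n \to X$ and $u_n'\colon \ell_2^n \to X^*$ with $\langle u_n'v,u_nw\rangle = \langle v,w\rangle$ \cite{FT,Pis}.
\item Every bounded operator from a $C^*$-algebra to a weakly sequentially complete space is weakly compact \cite[Theorem~4.2]{ADG}.
\item The group $\Aut(\mu)$ of measure-preserving transformations of $[0,1]$, and the groups $L_0([0,1],O(n))$, are extremely amenable (see \cite{Pes}).
Hence so is $L_0([0,1],O(H)) \rtimes \Aut(\mu)$ for separable $H$.
\end{enumerate}
\end{fct}

There are two cases, according to whether $X$ contains $\ell_1$.
The second will turn out to be empty, but only once the main theorem is proved.

\begin{prp}
\label{prp:NoL1}
If $X$ does not contain $\ell_1$, then some interpreted Hilbert space has a non zero Gaussian type.
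\end{prp}
\begin{proof}
By Fact~\ref{fct:Banach}(i) and Rosenthal's $\ell_1$ Theorem, $X$ is reflexive, and by saturation so are all models of $T$.
Add a sort for a second Banach space, with a pairing which is norming on both sides.
By reflexivity the new space is necessarily the dual.
The resulting theory is therefore uncountably categorical, hence complete and stable, and we work in it for the moment.

By Fact~\ref{fct:Banach}(ii) and Lemma~\ref{lem:Milman}, there is a vector $z = (a,a^*) \in X \oplus_\infty X^*$ which is Gaussian over a separable model $N$ and satisfies $\langle a^*,a\rangle = 1$.
Let $G = \Aut(\fD/N)$ and $\phi(g) = \langle a^*,ga\rangle$.
The pairing of independent centred vectors is zero.
So pairings are preserved by $y \mapsto y(v)$ for $|v|=1$, and therefore by the map of Proposition~\ref{prp:Hat}.
For $S = \sum\lambda_gg$ with $\|S\|_* < 1$, Lemma~\ref{lem:Contraction} gives
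\[
\Bigl|\sum\lambda_g\phi(g)\Bigr| \leq \|\gamma(z)\|\,\|\gamma(Sz)\| \leq \|z\|^2.
\]
Thus $\phi$ is bounded on the group $C^*$-algebra, and $\phi(g) = \langle\eta,g\xi\rangle$ in some orthogonal representation of $G$.
Projecting $\xi$ and then $\eta$, we may assume that both are cyclic.

Since $\langle h\eta,g\xi\rangle = \langle ha^*,ga\rangle$, we may define $\iota(ga) = g\xi$ on the set $P$ of realisations of $\tp(a/N)$, and $\iota$ respects all linear relations in $P$.
Approximating $\xi$ by combinations of the $h\eta$, we see that $b \mapsto \langle\iota(a),\iota(b)\rangle$ is a uniform limit of formulae on $P$.
It is invariant over $Na$, so it is a continuous function of $\tp(ab/N)$.
Automorphisms of models of $T$ extend to the dual, so the new sort does not change this space of types.
Hence $\iota$ interprets a Hilbert space in $T$, and $\iota(a)$ is Gaussian and non zero.
\end{proof}

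In the second case we use the fact that a Gaussian variable in $L_1$ can be multiplied by a sign function without changing its law.
The Hilbert space will be built from these multipliers.

\begin{prp}
\label{prp:L1}
If $X$ contains $\ell_1$, then some interpreted Hilbert space has a non zero Gaussian type.
\end{prp}
\begin{proof}
By James's distortion theorem and saturation, $X$ contains $L_1[0,1]$ isometrically.
It therefore contains $L = L_1([0,1];H)$, where $H = H_0 \oplus H_1$ with both summands separable and infinite-dimensional.
The last group of Fact~\ref{fct:Banach}(iv) acts continuously on the compact space of types of isometric copies of $L$.
Taking a fixed point, we may assume that it acts on $L$ by elementary maps.

The subspaces $L_1 \otimes e_i$, for an orthonormal basis $(e_i)$ of $H$, form an indiscernible set.
So the type of $L$ over $B = L_1([0,1];H_0)$ is stationary, and we may assume that $B \subseteq \fC$ and $L \ind_B \fC$.
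For orthonormal $e,e' \in H_1$, the subspace $L_1 \otimes e$ is Gaussian over $\fC$, and $L_1 \otimes e'$ is an independent copy.
Let $a = 1 \otimes e$ and $\sigma = \tp(a/\fC)$, and write $ra$ for $r \otimes e$.
Every measurable field of unit vectors of $H_1$ realises $\sigma$, and $\sigma$ is definable over $A = 1 \otimes H_0$.
Fix a separable model $A \subseteq N \prec \fC$.
Call a tuple \emph{admissible} if it is Gaussian over $\fC$ and all its coordinates realise $\sigma$.

First, let $\bar b = (b_j)_{j \geq 0}$ be admissible.
We claim that some group $G$ acts on a Gaussian subspace containing $\bar b$, by linear maps elementary over $\fC$, in such a way that all $b_j \in Gb_0$.
Let $G$ be free on generators $s_j$, $j \geq 1$.
Amalgamate copies $\bar b^g$ of $\bar b$ independently along the Cayley tree of $G$, identifying $b^g_j$ with $b^{gs_j}_0$.
By Lemma~\ref{lem:Regression}, attaching a copy along a vector adds linear functions of that vector and an independent Gaussian tuple.
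So the amalgam is Gaussian and the types involved are stationary.
The type of the amalgam is then unique, hence invariant under translation, which proves the claim.
By Lemma~\ref{lem:Contraction},
\begin{equation}
\label{eq:Cstar}
\|Sb_0\| \leq \|S\|_* \qquad (S \in \bR G).
\end{equation}
By Fact~\ref{fct:Banach}(iii), every admissible sequence is relatively weakly compact.

Second, let $(a,b)$ be admissible.
Write $b = \xi + w$ by Lemma~\ref{lem:Regression}, where $(a,\xi,w)$ does not fork over a separable $N_1$ with $N \preceq N_1 \prec \fC$.
Since $N_1w \ind_N a$, the type $\tp(b/Na)$ is stationary.
Independent conjugates of $N_1$ in $\fC$ yield a Morley sequence in this type which is admissible.
So $E_{Na}b$ exists.
We claim that it is a weakly continuous function of $\tp(b/Na)$, on the set of these types.
Indeed, let $q_\alpha \to q$, and choose $m$ such that the average of $m$ independent realisations of $q$ is at distance less than $\eps$ from the mean of $q$.
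By separate continuity of the non forking product, the same holds for independent realisations of some $q_{\alpha_1},\ldots,q_{\alpha_m}$, taken from any given subnet.
Taking means, we see that the mean of $q$ is in the closed convex hull of the means of every subnet.
This is weak convergence.

Third, choose $f \in X^*$ with $\|f\| = f(a) = 1$.
For an admissible pair $(b,b')$, let $\beta(b,b') = f(E_{Na}b'')$, where $(a,b'') \equiv_\fC (b,b')$.
This is a continuous function of $\tp(bb'/N)$.
We have $\beta(b,b) = 1$, and $|\sum\lambda_j\beta(b_0,b_j)| \leq \|\sum\lambda_jb_j\|$ for admissible $\bar b$.
By \eqref{eq:Cstar}, $g \mapsto \beta(b_0,gb_0)$ is a unital contractive functional on the real group $C^*$-algebra, hence a state.
So $\beta$ extends to a symmetric positive semi-definite bilinear form on the span of each admissible tuple.
It vanishes on independent pairs.
For $\{\pm1\}$-valued functions $r,r'$ and $|t| < 1$ we have
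\[
1 + t\beta(ra,r'a) \leq \|ra + tr'a\| = 1 + t\int rr', \qquad \text{so} \qquad \beta(ra,r'a) = \int rr'.
\]

Call such a function $r$ \emph{balanced} if $\int r = 0$.
Fourth, we claim that if $r$ is balanced, $(a,b,b')$ is admissible and $ab \equiv_\fC ab' \equiv_\fC (a,ra)$, then $\beta(b,b') = 1$.
Let $x = (a+b)/2$, $y = (a-b)/2$ and $x' = (a+b')/2$, and let tildes denote an independent copy.
The vector $x + \tilde y$ has the type of the field equal to $e$ where $r = 1$ and to $e'$ elsewhere, so it realises $\sigma$.
Also, $x$ and $\tilde x'$ are independent realisations of one Gaussian type of norm $1/2$.
Hence for all $t$,
\[
\tfrac12 + t\beta(y,x') = \beta(x+\tilde y,\,x+t\tilde x') \leq \|x+t\tilde x'\| = \tfrac12\sqrt{1+t^2}.
\]
So $0 = 4\beta(y,x') = 1-\beta(b,b')$, as claimed.

We can now define the Hilbert space.
Fix a balanced $r_0$, let $c_0$ enumerate a separable model with $B \subseteq c_0 \prec \fC$, and let $P$ be the set of realisations of $\tp(c_0/A)$.
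Each $c \in P(\fC)$ determines a conjugate $q_c$ of $\tp(a,r_0a/\fC)$.
By Lemma~\ref{lem:Regression} it is realised by $(a,b_c)$ with $b_c = \xi(c,a)+w_c$, where $\xi$ is a fixed $A$-definable function and the type of $w_c$ is definable uniformly in $c$.
Take $a$ and the various $w_c$ independent over $\fC$, and let $\rho(c,c') = \beta(b_c,b_{c'})$.
Then $\tp(b_cb_{c'}/N)$, and hence $\rho(c,c')$, depends continuously on $\tp(cc'/N)$.
By the fourth step, it makes no difference whether $w_c$ and $w_{c'}$ are equal or independent when $c = c'$.
So $\rho$ is a continuous positive semi-definite kernel on $P$, and interprets a Hilbert space $Y$.

The group $\Aut(\mu)$ fixes $A$ and is transitive on balanced functions.
So for each balanced $r$ there is $c_r \in P(\fC)$ with $q_{c_r} = \tp(a,ra/\fC)$.
By the fourth step and the Cauchy--Schwarz inequality, $\rho(c_r,c_{r'}) = \beta(ra,r'a) = \int rr'$.
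Thus $r \mapsto \iota(c_r)$ extends to a linear isometry from the mean zero part of $L_2[0,1]$ into $Y$.

Finally, consider the Rademacher sums $\sum v_ir_i$ with $|v| = 1$.
They are bounded in $L_4$, so each is within $\eps$ in $L_2$ of a function $C_\eps g$ with $|g| \leq 1$ and $\int g = 0$.
Such a $g$ is in the closed convex hull of the balanced functions, and by random sampling it is within $2/\sqrt m$ of an average of $m$ of them.
So the images of the Rademacher sums form a tight set of unit vectors of $Y$, and Lemma~\ref{lem:Milman} applies.
\end{proof}

\section{The structure of uncountably categorical Banach spaces}
\label{sec:Banach}

By the last two sections there is a pure Hilbert space $Y$ over a separable model $M$, and every model containing $M$ is of the form $[F]$.
Write $X_F = X([F])$, so that $X_{\{0\}} = X(M)$.
It remains to show that $X_F$ depends linearly on $F$.
All subspaces of $Y$ considered below are small.

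\begin{lem}
\label{lem:Rigid}
After enlarging $M$, we have $X_F \subseteq \dcl(MF)$ for all $F$.
\end{lem}
\begin{proof}
Let $P_F$ denote the orthogonal projection onto $F$.
If $\|P_{F_n}-P_{F_n'}\| \to 0$, then $\prod_\cU[F_n] = \prod_\cU[F_n']$ by Proposition~\ref{prp:Ultra} and Theorem~\ref{thm:Lattice}.
So there is $\delta > 0$ such that $\|P_F-P_{F'}\| < \delta$ implies $d(x,X_{F'}) \leq \|x\|/4$ for all $x \in X_F$.
Suppose that in this situation an automorphism $s$ preserves $X_F$ and is the identity on $X_{F'}$.
Then $\|s^n-1\| \leq 1/2$ on $X_F$ for all $n$.
The averages $s_m = \frac1m\sum_{n<m}s^n$ are thus uniformly invertible on $X_F$, while $s_m(s-1) \to 0$.
So $s$ is the identity on $X_F$.

Fix a separable infinite-dimensional $F_0$.
Let $s$ fix $M$ and some $F_1 \supseteq F_0$ pointwise, as well as $X_{F_0}$.
Since Grassmannians are connected, $s$ is the identity on $X_F$ for each finite-dimensional $F \subseteq F_1$, hence on $X_{F_1}$.
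Now replace $M$ with $[F_0]$ and $Y$ with $Y \ominus F_0$.
\end{proof}

Every $\bK$-linear isometry $u\colon F \to Y$ now induces a well defined isometry $X_F \to X_{uF}$, which we also denote by $u$.

\begin{lem}
\label{lem:Additive}
If unitaries $u_1$ and $u_2$ of $Y$ are supported on orthogonal subspaces, then $(1-u_1)(1-u_2) = 0$ on $X$.
\end{lem}
\begin{proof}
Let $F_1 \perp F_2$ and $x \in X_{F_1 \oplus F_2}$.
Embed $G_n = (F_1 \oplus F_2) \otimes \bR^n$ in $Y$, and let $\Delta_n = (F_1 \oplus F_2) \otimes (1,\ldots,1)$.
Let $x_{ij}$ be the image of $x$ under the isometry which sends $F_1$ to $F_1 \otimes e_i$ and $F_2$ to $F_2 \otimes e_j$, and let
\[
s_n = \sum_i x_{ii} - \frac1n\sum_{i,j}x_{ij}.
\]
We claim that $s_n = 0$ for some $n \geq 2$.
If not, let $s = (s_n/\|s_n\|)_\cU$.
By Proposition~\ref{prp:Ultra}, $Y(M^\cU s) = Y(M^\cU) \oplus K$ for a separable $K \subseteq \prod_\cU G_n$.
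The group $\prod_n \operatorname{Sym}(n)$, acting on the factors $\bR^n$, fixes $M^\cU$ and $s$, so it preserves $K$.
For unit vectors $w,w' \in G_n \ominus \Delta_n$, Schur's orthogonality relations bound the average of $(\operatorname{Re}\langle\pi w,w'\rangle)^2$ over $\pi \in \operatorname{Sym}(n)$ by $1/(n-1)$.
So the orbit of $w$ has a $1$-separated subset of size at least $(n-1)/4$.
Consequently every vector outside $\prod_\cU\Delta_n$ has a non separable orbit.
Therefore $K \subseteq \prod_\cU\Delta_n$, and $s \in \prod_\cU[\Delta_n]$.

On the other hand, consider the average over $\operatorname{Sym}(n)$ acting on $F_1 \otimes \bR^n$ alone.
It is a contraction which fixes $X_{\Delta_n}$ and annihilates $s_n$.
So $d(s_n,X_{\Delta_n}) \geq \|s_n\|/2$, a contradiction which proves the claim.

Subtracting from $s_n$ its image under a transposition of the first index, we obtain $x_{11}-x_{12}-x_{21}+x_{22} = 0$.
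In other words, write $x(j_1,j_2)$ for the image of $x$ under isometries $j_1,j_2$ of $F_1,F_2$ into two fixed large orthogonal subspaces.
Then
\[
x(j_1,j_2)-x(j_1,j_2')-x(j_1',j_2)+x(j_1',j_2') = 0
\]
whenever $j_i$ and $j_i'$ have orthogonal ranges for $i=1,2$.
Passing through third isometries with ranges orthogonal to both, we see that it holds for all $j_i,j_i'$.
Given $x \in X$, we may choose the $F_i$ so that $x \in X_{F_1 \oplus F_2}$ and $u_i$ is supported on $F_i$, and the lemma follows.
\end{proof}

\begin{prp}
\label{prp:Linear}
There are $k \geq 1$ and an $M$-invariant isomorphic linear embedding $\Lambda\colon Y^k \to X$ such that $X_F = X(M) \oplus \Lambda(F^k)$ for all $F$.
\end{prp}
\begin{proof}
Let $\tau_F = 1-2P_F$.
Then $R_F = (1-\tau_F)/2$ is a contractive projection of $X$, whose range we denote by $X_F^\circ$.
By Lemma~\ref{lem:Additive}, for $F_1 \perp F_2$ we have
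\[
R_{F_1}R_{F_2} = 0, \qquad R_{F_1 \oplus F_2} = R_{F_1}+R_{F_2}.
\]
By the same lemma, $X_F^\circ$ is fixed by the unitaries supported on subspaces of $F^\perp$.
Since $X_{F \oplus F'} \cap X_{F \oplus F''} = X_F$ for $F' \perp F''$, it follows that $X_F^\circ \subseteq X_F$.
If $x \in X_F$ and $R_Fx = 0$, then $R_{F'}x = 0$ for all $F' \supseteq F$, hence for all $F'$.
Some $\tau_{F'}$ sends $F$ to an orthogonal subspace, so $x \in X(M)$.
Thus
\[
X_F = X(M) \oplus X_F^\circ, \qquad X^\circ_{F_1 \oplus F_2} = X^\circ_{F_1} \oplus X^\circ_{F_2}.
\]

Fix a unit vector $e \in Y$ and let $V = X^\circ_{\bK e}$.
By Proposition~\ref{prp:Ultra}, $[\bK e]^\cU = [Y(M^\cU) \oplus \bK e]$.
Computing the vectors of this model in two ways gives $X(M)^\cU \oplus V^\cU = X(M)^\cU \oplus V$.
So $V^\cU = V$, and $V$ is finite-dimensional.

For $x \in V$ and a unit vector $h \in Y$, let $x(h)$ be the image of $x$ under $e \mapsto h$.
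For $\|h\| \leq 1$ let $x(h) = R_{\bK h}\,x(h+h')$, where $h' \perp h$ and $\|h+h'\| = 1$; this does not depend on $h'$.
Then
\[
R_F\,x(h) = x(P_Fh).
\]
For a unit vector $h$ this holds because $\tau_F$ and $\tau_{\bK P_Fh}$ agree on $h$.
The general case follows by choosing $h'$ orthogonal to $F$ as well.
In particular $x(h_1+h_2) = x(h_1)+x(h_2)$ when $h_1 \perp h_2$.

Now let $h_1,h_2 \in F$ be any vectors of norm at most $1/2$, and let $j\colon F \to F^\perp$ be an isometry.
Then $h_1+jh_1 \perp h_2-jh_2$.
Applying $R_F$ to the corresponding identity we obtain $x(h_1+h_2) = x(h_1)+x(h_2)$ again.
Being bounded, $h \mapsto x(h)$ agrees near zero with a real linear map $L_x$.
It does so on the whole unit ball, since every vector is a sum of small orthogonal ones.

The map $L_x$ commutes with unitaries, so it is $M$-invariant.
For $\alpha \in \bK$ we have $L_x \circ \alpha = L_{x'}$ with $x' = L_x(\alpha e)$.
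This makes $V$ a vector space over $\bK$, with a basis $x_1,\ldots,x_k$, and $k \geq 1$ because $X \neq X(M)$.
Let $\Lambda(h_1,\ldots,h_k) = \sum L_{x_i}h_i$.
It maps $(\bK e)^k$ bijectively onto $V$, hence $F^k$ bijectively onto $X_F^\circ$ for each finite-dimensional $F$.
Every member of $Y^k$ lies in some $F^k$ with $\dim F = k$, and all such $F$ are conjugate.
So $\Lambda$ is bounded below, and the case of arbitrary $F$ follows by density.
\end{proof}

We can now remove the base model and prove the theorem of the introduction.

\begin{thm}
\label{thm:Main}
Let $T$ be an uncountably categorical theory of Banach structures, $A = \acl^{eq}(\emptyset)$ and $X_0 = X(A)$.
There are a subspace $\bH \subseteq X$ whose unit sphere is the set of realisations of a complete type over $A$, an $A$-definable structure of Hilbert space over $\bK \in \{\bR,\bC,\mathbb H\}$ on $\bH$ which induces its norm, and an $A$-definable isomorphic linear embedding $\Lambda\colon \bH^k \to X$, such that:
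\begin{enumerate}
\item $X(N) = X_0 \oplus \Lambda\bigl(\bH(N)^k\bigr)$ for every model $N$.
\item Every $\bK$-linear isometry $\bH(N) \to \bH(N')$ extends to an elementary embedding $N \to N'$.
Two models are isomorphic if and only if $\dim\bH(N) = \dim\bH(N')$.
\item $T$ is SFB.
\end{enumerate}
\end{thm}
\begin{proof}
Item (iii) follows from Theorem~\ref{thm:SFB} and Propositions~\ref{prp:NoL1} and~\ref{prp:L1}.

Take $M$, $Y$ and $\Lambda$ as in Proposition~\ref{prp:Linear}.
The norm of $\Lambda(h,0,\ldots,0)$ is constant on the unit sphere of $Y$, so after rescaling we may identify $Y$ with a subspace of $X$.
We have $X = X(\fC) \oplus \Lambda\bigl((Y \ominus Y(\fC))^k\bigr)$, and the second summand consists exactly of the vectors which are centred over $\fC$.
By \eqref{eq:Indep}, a tuple of such vectors does not fork over $M$.
The same then holds for every conjugate of $M$ in $\fC$, including one independent from $M$.
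So such a tuple does not fork over $A$.

It follows that every tuple in $\Lambda(Y^k)$ is independent from $M$ over $A$.
Conversely, if $x \ind_A M$ then $E_Ax = E_Mx$, so $x \in X_0 \oplus \Lambda(Y^k)$.
In particular means over $A$ always exist.
Fix a unit vector $h \in Y$, and let $\bH$ consist of the real multiples of realisations of $\tp(h/A)$.
Define the scalars and the components of $\Lambda$ on $\bH$ by the types $\tp(h,\alpha h/A)$ and $\tp(h,L_{x_i}h/A)$.
Any tuple in $\bH$ can be moved over $A$ to be independent from $M$.
By stationarity it then lies in $Y$, where the new operations agree with the old ones.
Consequently $\bH$ is a Hilbert space over $\bK$, the type over $A$ of a tuple in $\bH$ is determined by its Gram matrix, and $\Lambda$ is an isomorphism from $\bH^k$ onto $\ker E_A$.

The maps $E_A$, $\Lambda$ and $\Lambda^{-1}$ are $A$-invariant, so they preserve every model.
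This gives (i).
A $\bK$-linear isometry $\bH(N) \to \bH(N')$ is elementary over $A$, so by (i) it extends to $N$, and the extension is onto if the isometry is.
Conversely, $\dim\bH(N)$ can be read from the Banach space $X(N)/X_0$.
\end{proof}

\begin{cor}[Baldwin--Lachlan Theorem for Banach structures]
An uncountably categorical theory of Banach structures has either one or $\aleph_0$ separable models up to isomorphism.
\end{cor}
\begin{proof}
There is at most one model in each dimension.
If no model has finite dimension, we are done.
Otherwise, let $\bH(N)$ be finite-dimensional, let $F \supseteq \bH(N)$ be any finite-dimensional subspace of $\bH$, and let $N'$ be atomic over $NF$.
A vector of $\bH$ which is orthogonal to $F$ is independent from $F$ over $A$, and $N \subseteq \dcl(AF)$.
By Lemma~\ref{lem:Dom}, such a vector is independent from $N'$.
So $\bH(N') = F$, and all large finite dimensions occur.
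\end{proof}

\begin{cor}[Zilber's Theorem for Banach structures]
Let $T$ be a totally categorical theory of Banach structures.
Then every model of $T$ is linearly isomorphic to a Hilbert space, and $T_P$ is $\aleph_0$-categorical.
\end{cor}
\begin{proof}
By $\aleph_0$-categoricity the unit ball of $X_0$ is compact, so $X_0$ is finite-dimensional and Theorem~\ref{thm:Main}(i) gives the first assertion.
By \cite{BBH}, if a stable theory is $\aleph_0$-categorical and SFB then $T_P$ is $\aleph_0$-categorical, so Theorem~\ref{thm:Main}(iii) gives the second.
\end{proof}

\begin{rmk}
One cannot replace ``isomorphic'' with ``isometric'', nor dispense with $X_0$ in Theorem~\ref{thm:Main}.
Henson \& Raynaud \cite{HR} show that $E \oplus_2 \ell_2$ is totally categorical for every finite-dimensional $E$, and they construct uncountably categorical spaces which are not isomorphic to a Hilbert space.
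\end{rmk}

\begin{thebibliography}{KLW}

\bibitem[ADG]{ADG} C.~A. Akemann, P.~G. Dodds and J.~L.~B. Gamlen, \emph{Weak compactness in the dual space of a $C^*$-algebra}, J. Funct. Anal. \textbf{10} (1972), 446--450.

\bibitem[Ben]{Ben} I. Ben Yaacov, \emph{Uncountable dense categoricity in cats}, J. Symbolic Logic \textbf{70} (2005).

\bibitem[BBH]{BBH} I. Ben Yaacov, A. Berenstein and C.~W. Henson, \emph{Almost indiscernible sequences and convergence of canonical bases}, J. Symbolic Logic \textbf{79} (2014).

\bibitem[BU]{BU} I. Ben Yaacov and A. Usvyatsov, \emph{Continuous first order logic and local stability}, Trans. Amer. Math. Soc. \textbf{362} (2010), 5213--5259.

\bibitem[BP]{BP} D.~P. Blecher and V.~I. Paulsen, \emph{Explicit construction of universal operator algebras and applications to polynomial factorization}, Proc. Amer. Math. Soc. \textbf{112} (1991).

\bibitem[CH]{CH} A. Chevalier and E. Hrushovski, \emph{Piecewise interpretable Hilbert spaces}, arXiv:2110.05142.

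\bibitem[FHS]{FHS} I. Farah, B. Hart and D. Sherman, \emph{Model theory of operator algebras I: stability}, Bull. London Math. Soc. \textbf{45} (2013).

\bibitem[FT]{FT} T. Figiel and N. Tomczak-Jaegermann, \emph{Projections onto Hilbertian subspaces of Banach spaces}, Israel J. Math. \textbf{33} (1979).

\bibitem[GL]{GL} S. Guerre and J.-T. Lapresté, \emph{Quelques propriétés des espaces de Banach stables}, Israel J. Math. \textbf{39} (1981).

\bibitem[HS]{HS} U. Haagerup and E. St\o rmer, \emph{Equivalence of normal states on von Neumann algebras and the flow of weights}, Adv. Math. \textbf{83} (1990).

\bibitem[Han1]{Han1} J. Hanson, \emph{Indiscernible subspaces and minimal wide types}, arXiv:2004.03062.

\bibitem[Han2]{Han2} J. Hanson, \emph{Strongly minimal sets and categoricity in continuous logic}, arXiv:2011.00610.

\bibitem[HI]{HI} J. Hanson and T. Ibarlucía, \emph{Approximate isomorphism of randomization pairs}, arXiv:2202.04151.

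\bibitem[HR]{HR} C.~W. Henson and Y. Raynaud, \emph{Asymptotically Hilbertian modular Banach spaces: examples of uncountable categoricity}, arXiv:1606.03122.

\bibitem[KLW]{KLW} N.~J. Kalton, E. Lorist and L. Weis, \emph{Euclidean structures and operator theory in Banach spaces}, Mem. Amer. Math. Soc. \textbf{288} (2023).

\bibitem[KM]{KM} J.-L. Krivine and B. Maurey, \emph{Espaces de Banach stables}, Israel J. Math. \textbf{39} (1981).

\bibitem[Mar]{Mar} J.~L. Marcolino Nhany, \emph{La stabilité des espaces $L^p$ non-commutatifs}, Math. Scand. \textbf{81} (1997).

\bibitem[MS]{MS} V.~D. Milman and G. Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem[Nee]{Nee} K.-H. Neeb, \emph{Unitary representations of unitary groups}, in Developments and retrospectives in Lie theory, Springer, 2014.

\bibitem[Pes]{Pes} V. Pestov, \emph{Dynamics of infinite-dimensional groups}, University Lecture Series 40, Amer. Math. Soc., 2006.

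\bibitem[Pil]{Pil} A. Pillay, \emph{Geometric stability theory}, Oxford University Press, 1996.

\bibitem[Pis]{Pis} G. Pisier, \emph{Holomorphic semi-groups and the geometry of Banach spaces}, Ann. of Math. \textbf{115} (1982).

\bibitem[SU1]{SU1} S. Shelah and A. Usvyatsov, \emph{Model theoretic stability and categoricity for complete metric spaces}, Israel J. Math. \textbf{182} (2011).

\bibitem[SU2]{SU2} S. Shelah and A. Usvyatsov, \emph{Minimal stable types in Banach spaces}, Adv. Math. \textbf{355} (2019), 106738; arXiv:1402.6513.

\end{thebibliography}

\end{document}
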